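\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newcommand{\R}{{\mathbf R}}
\newcommand{\dv}{\operatorname{div}}
\begin{document}
\title{Prescribed Jacobians and Incompressible Maps: Integer Regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
The prescribed Jacobian equation is a single equation for the $n\ge 2$
components of a map $A$,
\begin{equation}
\det DA=\rho. \label{jac}
\end{equation}
It asks for coordinates in which a given mass density $\rho$ becomes uniform.
Its linearization at the identity is
\begin{equation}
\dv V=\rho-1. \label{lin}
\end{equation}
Both equations are of first order, so one looks for solutions that have one
derivative more than $\rho$.

Moser (\cite{mos}) solved (\ref{jac}) for smooth densities by means of a flow.
Dacorogna and Moser (\cite{dm}) obtained the gain of a derivative in H\"older
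spaces: on a smooth bounded connected domain, a positive density of average one
and of class $C^{k,\alpha}$, with $k\ge0$ and $0<\alpha<1$, is the Jacobian of a
$C^{k+1,\alpha}$ diffeomorphism. Other classes are studied in (\cite{ry}). The
gain is lost when $k=\alpha=0$. Burago and Kleiner (\cite{bk}) and McMullen
(\cite{mcm}) found positive continuous densities that are not Jacobians of
bi-Lipschitz maps, and there are corresponding results for (\ref{lin})
(\cite{pre}, \cite{mcm}, \cite{bb}, \cite{cur}). Whether a density of class
$C^k$, with $k\ge1$ an integer, is the Jacobian of a $C^{k+1}$ map has remained
an open problem (\cite{cdk}, p.~192; \cite{tei}, Section 1). Differentiating the
equation does not reduce it to the known examples, because a $k$-th derivative
of a $C^k$ function is always the divergence of a $C^1$ field.

In this paper we show that the answer is negative for every $k\ge1$ and every
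$n\ge2$. For a generic $\rho\in C^k$, equation (\ref{jac}) has no solution of
class $C^{k+1}$, or even $C^{k,1}$, in any ball (Theorem 2). Thus the theorem of
Dacorogna and Moser fails at both endpoints $\alpha=0$ and $\alpha=1$, at every
order. We also identify the densities for which the gain does occur. On a closed
manifold, and for any integer $r\ge2$, a positive density is the Jacobian of a
$C^r$ diffeomorphism if and only if the linear equation (\ref{lin}) has a $C^r$
solution (Theorem 1). No smallness is assumed.

A related question, which goes back to Palis and Pugh (\cite{pp}), is whether a
volume preserving map of class $C^r$ is a $C^r$ limit of smooth volume
preserving maps. Zehnder (\cite{ze}) treated symplectic maps, hence $n=2$, and
volume preserving maps with H\"older continuous derivatives. Avila (\cite{av})
settled the case $r=1$. The case of an integer $r\ge2$ is sometimes quoted as a
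consequence of the H\"older theory (see the introduction of \cite{av}). One
smooths the map, and then corrects a Jacobian that is $C^{r-1}$ close to one by
a map that is $C^r$ close to the identity. Teixeira (\cite{tei}) pointed out
that the estimates of (\cite{dm}) have not been established in integer classes,
and Theorem 2 shows that the estimate needed here is false. We prove that the
approximation is nevertheless possible, on closed manifolds, for every integer
$r\ge1$ (Theorem 3). For $r=1$ this gives a short proof of the compact case of
Avila's theorem.

\section{Eulerian and Lagrangian Descriptions}
Let $M$ be a closed connected manifold of dimension $n$ with a smooth volume
form $\mu$. We fix a Riemannian metric whose volume form is $\mu$. In
coordinates, $D^jw$ is the array of partial derivatives of order $j$, and
$|D^jw|$ is the largest modulus of its entries. We write $\|w\|_j$ for the
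supremum of $|D^iw|$ over all points and all $i\le j$. On $M$ it is computed in
a fixed finite atlas. A dot denotes the derivative with respect to a parameter.

The Eulerian description of a moving density is the continuity equation
\begin{equation}
\dot\rho_t+\dv(\rho_tu_t)=0. \label{cont}
\end{equation}
If $\rho_t$ and $u_t$ are smooth, and $\dot X_t=u_t(X_t)$ with
$X_{t_0}={\rm id}$, then
\begin{equation}
X_t^*(\rho_t\mu)=\rho_{t_0}\mu. \label{mass}
\end{equation}
For instance, let $V$ be smooth and let $a=\dv V>-1$. The choice
\begin{equation}
\rho_t=1+ta,\qquad u_t=-\frac{V}{1+ta},\qquad t_0=0 \label{moser}
\end{equation}
gives $X_1^*((1+a)\mu)=\mu$, so $X_1^{-1}$ has Jacobian $1+a$. This is Moser's
construction.

The Lagrangian description starts from a moving map. Let $N\subset\R^d$ be a
closed $n$-dimensional manifold with a smooth volume form $\nu$. Let $\pi$ be a
smooth retraction onto $N$, defined near the closure of a bounded tubular
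neighborhood ${\cal U}$. The form $\Omega=\pi^*\nu$ is closed. For a $C^1$ map
$A:M\to{\cal U}$ we define a function $J[A]$ and linear maps
$G[A]:\R^d\to T_xM$ by
$$
A^*\Omega=J[A]\,\mu,\qquad A^*(\iota_b\Omega)=\iota_{G[A]b}\,\mu
\quad(b\in\R^d).
$$
Thus $J[A]$ is the Jacobian of $\pi\circ A$, and $G[A]$ plays the role of the
adjugate of $DA$. Both are smooth functions of $(x,A,DA)$. For a smooth family
of maps, Cartan's formula reads
\begin{equation}
\partial_tJ[A_t]=\dv\big(G[A_t]\dot A_t\big). \label{cartan}
\end{equation}

\begin{prop}
Let $A_0,A_1$ be $C^1$ maps such that $A_t=(1-t)A_0+tA_1$ takes values in
${\cal U}$ for $0\le t\le1$. There is a continuous vector field $W$ such that
$$
J[A_1]-J[A_0]=\dv W,\qquad \|W\|_0\le C\|A_1-A_0\|_0 .
$$
The identity holds in the sense of distributions, and $C$ depends on the maps
only through a bound for their $C^1$ norms.
\end{prop}
For the {\bf proof}, set $W=\int_0^1G[A_t](A_1-A_0)\,dt$. For smooth maps the
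identity is (\ref{cartan}) integrated in $t$, and both sides pass to $C^1$
limits.

The point of this classical formula is that no derivative of $A_1-A_0$ appears
in the bound. The same integration by parts, applied to pull-backs of one-forms,
saves a derivative for the Euler equations in (\cite{con}, Proposition 4).

We smooth with the heat semigroup $e^{s\Delta}$. On functions
$\Delta=\dv\nabla$. On vector fields, identified with one-forms, $-\Delta$ is
the Hodge Laplacian, so that
$$
\dv e^{s\Delta}=e^{s\Delta}\dv .
$$
For integers $0\le i\le j$ and for $0<s\le1$ we have the standard bounds
\begin{equation}
\|e^{s\Delta}w\|_j\le Cs^{-(j-i)/2}\|w\|_i, \label{heat}
\end{equation}
and $e^{s\Delta}w\to w$ in $C^i$ as $s\to0$ if $w\in C^i$. These facts are
proved as for a mollifier. Indeed, in a chart the heat kernel is, up to a
uniformly smooth error, of the form $s^{-n/2}\kappa_s(x,(x-y)/\sqrt s)$, where
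$\kappa_s$ and its derivatives decay rapidly in the second variable, uniformly
in $s$ (\cite{bgv}, Chapter 2).

\section{The Divergence Formulation}
In the classes $C^r$ with $r\ge2$, the Jacobian equation is solvable exactly
when its linearization is.

\begin{thm}
Let $r\ge2$ be an integer and let $\rho\in C^{r-1}(M)$ be positive. There is a
$C^r$ diffeomorphism $A$ of $M$ with $A^*\mu=\rho\mu$ if and only if there is a
$C^r$ vector field $V$ with $\dv V=\rho-1$.
\end{thm}
In particular, the positive Jacobians of $C^r$ diffeomorphisms form a convex
set.

In both directions of the {\bf proof} we deform the given object by the heat
flow. The heat equation was combined with Moser's construction in (\cite{asv}).
If $w\in C^r$ and $w_s=e^{s\Delta}w$, then (\ref{heat}), the equation
$\dot w_s=\Delta w_s$ and the assumption $r\ge2$ give
\begin{equation}
\|w_s\|_r+\|\dot w_s\|_0\le C,\qquad
\|w_s\|_{r+1}+\|\dot w_s\|_{r-1}\le Cs^{-1/2}. \label{ws}
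\end{equation}
These bounds are integrable at $s=0$. The only term that we shall meet without
an integrable bound is $D^r\dot w_s$, and it will be integrated by parts in $s$.

Suppose first that $A$ is given. Take $(N,\nu)=(M,\mu)$, embedded in $\R^d$, and
let $A_s=e^{s\Delta}A$, component by component. For small $s_0$, the maps $A_s$
with $s\le s_0$ take values in ${\cal U}$. By (\ref{ws}) and the chain rule,
$G_s=G[A_s]$ satisfies
$$
\|G_s\|_{r-1}\le C,\qquad \|G_s\|_r+\|\dot G_s\|_0\le Cs^{-1/2}.
$$
Therefore $\|G_s\dot A_s\|_{r-1}\le Cs^{-1/2}$, and in each chart the Leibniz
rule gives
$$
D^r(G_s\dot A_s)=G_sD^r\dot A_s+O(s^{-1/2})
=\partial_s\big(G_sD^rA_s\big)+O(s^{-1/2}).
$$
The product $G_sD^rA_s$ converges uniformly as $s\to0$. It follows that
$\int_\epsilon^{s_0}G_s\dot A_s\,ds$ converges in $C^r$, as $\epsilon\to0$, to a
field $W$. By (\ref{cartan}),
$$
\rho-1=\big(J[A_{s_0}]-1\big)-\dv W .
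$$
The left side has mean zero because $A$ is a diffeomorphism. So the smooth
function $J[A_{s_0}]-1$ has mean zero, and it is the divergence of a smooth
field. This produces $V$.

Conversely, suppose that $V$ is given. Put
$$
V_s=e^{s\Delta}V,\qquad \rho_s=1+\dv V_s=e^{s\Delta}\rho,\qquad
u_s=-\dot V_s/\rho_s .
$$
Then (\ref{cont}) holds for $s>0$, and $\rho_s\ge\min\rho$. By (\ref{ws}) we
have $\|1/\rho_s\|_{r-1}\le C$ and $\|1/\rho_s\|_r\le Cs^{-1/2}$. Hence
\begin{equation}
\|u_s\|_0\le C,\quad \|u_s\|_{r-1}\le Cs^{-1/2},\quad
D^ru_s=-\frac{D^r\dot V_s}{\rho_s}+O(s^{-1/2}). \label{us}
\end{equation}
Let $X_s$, $0<s\le s_0$, be the flow of $u_s$ with $X_{s_0}={\rm id}$. No point
moves by more than $Cs_0$, so for small $s_0$ we can follow each trajectory in a
single chart. By (\ref{us}), Gronwall's inequality and induction on $j$, the
derivatives $D^jX_s$ with $j\le r-1$ are bounded and satisfy
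$\partial_sD^jX_s=O(s^{-1/2})$. They converge uniformly as $s\to0$. At order $r$
the chain rule gives
$$
\partial_sD^rX_s=Du_s(X_s)D^rX_s+D^ru_s(X_s)(DX_s,\dots,DX_s)+O(s^{-1/2}).
$$
We remove the middle term with the correction
$$
Y_s=\frac{1}{\rho_s(X_s)}\,D^rV_s(X_s)(DX_s,\dots,DX_s).
$$
This quantity is bounded, and it converges uniformly as $s\to0$ because
$V_s\to V$ in $C^r$. Each of
$$
\partial_s\big(\rho_s(X_s)\big)=-(\rho_s\dv u_s)(X_s),\qquad
\partial_sDX_s,\qquad |D^{r+1}V_s|\,|u_s|
$$
is $O(s^{-1/2})$. So, up to $O(s^{-1/2})$, the only contribution to $\dot Y_s$
comes from $D^r\dot V_s$, and by (\ref{us}) it cancels the middle term above.
Consequently $Z_s=D^rX_s+Y_s$ obeys
$$
|\dot Z_s|\le Cs^{-1/2}(1+|Z_s|).
$$
Thus $Z_s$ is bounded and converges uniformly, and $X_s$ converges in $C^r$ to a
map $X_0$. By (\ref{mass}), $X_0^*(\rho\mu)=\rho_{s_0}\mu$. The map $X_0$ is
therefore a local diffeomorphism. It is homotopic to the identity, so it is a
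covering of degree one, that is, a diffeomorphism. Finally, (\ref{moser})
applied to $V_{s_0}$ gives a smooth diffeomorphism $B$ with
$B^*\mu=\rho_{s_0}\mu$. The map $A=B\circ X_0^{-1}$ satisfies $A^*\mu=\rho\mu$,
and Theorem 1 is proved.

\section{Local nonexistence}
The obstruction to the gain of a derivative is local. It involves neither
boundary conditions nor injectivity. We denote by $C^{k,1}$ the class of maps
whose derivatives of order $k$ are Lipschitz.

\begin{thm}
Let $n\ge2$ and $k\ge1$ be integers, and let $Q\subset\R^n$ be a closed cube.
There is a residual set of functions $\rho\in C^k(Q)$ such that, for every ball
$B\subset Q$, the equation $\det DA=\rho$ has no solution
$A\in C^{k,1}(B;\R^n)$. The same holds in the closed subspace of $C^k(Q)$
formed by the functions of $x_1,x_2$ alone.
\end{thm}
Take such a $\rho$ close to $1$, cut $\rho-1$ off outside a ball, and correct
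its mean by a small bump elsewhere. In this way one obtains, in any domain,
densities of average one, equal to $1$ near the boundary and arbitrarily $C^k$
close to $1$, that are not Jacobians of $C^{k,1}$ maps. Volume preserving charts
transfer these examples to $M$. Since $C^k\subset C^{k-1,1}$ and
$C^{k+1}\subset C^{k,1}$ locally, both endpoints of the H\"older theory fail.
For instance, there are Lipschitz densities with no $C^{1,1}$ solution.

There is also no a priori estimate for smooth data. If all smooth densities of
average one in a $C^k$ neighborhood of $1$ had solutions with a common $C^{k+1}$
bound, compactness would produce $C^{k,1}$ solutions for the examples above.

The last assertion of the theorem shows that Darboux's theorem with a gain of
one derivative, known in H\"older spaces (\cite{bd}, \cite{cdk}), fails in $C^k$
in every even dimension. Indeed, for positive $\rho$, a Darboux chart for
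$$
\rho(x_1,x_2)\,dx_1\wedge dx_2+dx_3\wedge dx_4+\dots+dx_{n-1}\wedge dx_n
$$
has Jacobian $\rho$.

We shall deduce Theorem 2, by a blow up argument, from a linear statement.

\begin{prop}
Let $n\ge2$, $k\ge1$ and $K>0$. There is a smooth function $g=g(x_1,x_2)$ on
$\R^n$, with $\|g\|_k\le k+4$, for which no vector field
$V\in C^{k,1}_{loc}(\R^n;\R^n)$ satisfies both of the following conditions:
$|D^{k+1}V|\le K$ almost everywhere, and $\dv V-g$ is a polynomial of degree at
most $k$.
\end{prop}
The function $g$ is a sum of nested plane waves. Constructions of this kind go
back to Ornstein (\cite{orn}); see (\cite{cfm}) for their formulation in terms
of laminates. As in (\cite{bk}), we force one derivative of the solution to grow
from scale to scale. The additional difficulty for $k\ge1$ is that all the
components of $D^kg$ must remain bounded. We first record the effect of a single
wave on averages.

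\begin{prop}
Let $p\in C_c^\infty(\R^n)$ be a probability density, let $\xi\ne0$, and let
$\eta\ge0$ be a smooth $1$-periodic function of mean one. For large $\lambda$,
let $p^\lambda$ be the probability density proportional to
$p(x)\eta(\lambda\xi\cdot x)$. Then
$$
\left|\int(p^\lambda-p)\,\partial_zF\,dx\right|
\le\frac{C}{\lambda}\,|z|\,\|DF\|_{L^\infty}
$$
for every Lipschitz function $F$ and every vector $z\perp\xi$. The constant
depends only on $p$, $\xi$ and $\eta$.
\end{prop}
\noindent{\bf Proof of Proposition 3.} Write $\eta-1=H'$ with $H$ periodic. Put
$v=\xi/(\xi\cdot\xi)$ and $\Theta=\lambda^{-1}p\,H(\lambda\xi\cdot x)$. In
$L^1$ we have
$$
\partial_v\Theta=p\,\eta(\lambda\xi\cdot x)-p+O(\lambda^{-1}),\qquad
\partial_z\Theta=O(|z|\lambda^{-1}).
$$
The first relation shows that
$\int p\,\eta(\lambda\xi\cdot x)\,dx=1+O(\lambda^{-1})$, and hence that
$p^\lambda-p=\partial_v\Theta+O(\lambda^{-1})$ in $L^1$. The conclusion follows
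from the identity
$\int\partial_v\Theta\,\partial_zF\,dx=\int\partial_z\Theta\,\partial_vF\,dx$.

\medskip
\noindent{\bf Proof of Proposition 2.} Fix $\epsilon>0$ so that
\begin{equation}
k\epsilon\le1,\qquad 2K(k+1)(k\epsilon)^{k+1}\le\epsilon^k/4. \label{eps}
\end{equation}
A {\it cycle} is the following list of $k+2$ pairs $(\xi,c)$, each made of a
direction and an amplitude:
$$
(e_1,\ \epsilon^k),\qquad
\left(i\epsilon e_1+e_2,\ -\frac{(-1)^{k-i}}{i!\,(k-i)!}\right),
\quad i=0,\dots,k.
$$
The tensor $(i\epsilon e_1+e_2)^{\otimes k}$ is a polynomial of degree $k$ in
$i$, and its $k$-th difference is $k!\,\epsilon^ke_1^{\otimes k}$. Therefore
\begin{equation}
\sum_{\rm cycle}c\,\xi^{\otimes k}=0. \label{cycle}
\end{equation}
We shall see that a cycle returns $D^kg$ to its initial value but increases
$\partial_1^{k+1}V^1$. We repeat the cycle $L$ times, with
$L>4K\epsilon^{-k}$, and obtain a list $(\xi_j,c_j)$, $1\le j\le m=(k+2)L$. Put
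$$
P_0=0,\qquad P_j=\sum_{i\le j}c_i\,\xi_i^{\otimes k}.
$$
Each summand has entries of modulus at most one, so (\ref{cycle}) gives
$|P_j|\le k+2$.

Choose smooth $1$-periodic functions $\eta,\zeta,\sigma$ as follows. The
function $\eta$ is nonnegative and has mean one. The function $\zeta$ takes
values in $[0,1]$, equals one on the support of $\eta$, and is supported in
$[0,1/4]$ modulo one. The function $\sigma$ satisfies $|\sigma^{(k)}|\le1$, and
$\sigma^{(k)}=1$ on the support of $\zeta$. Given frequencies
$\lambda_1,\dots,\lambda_m$, we define
$$
t_j=\lambda_j\,\xi_j\cdot x,\qquad \chi_0=1,\qquad
\chi_j=\chi_{j-1}\,\zeta(t_j),
$$
and
\begin{equation}
g=\sum_{j=1}^m c_j\lambda_j^{-k}\chi_{j-1}\,\sigma(t_j). \label{g}
\end{equation}
The principal part of $D^kg$ is
$$
\Gamma=\sum_{j=1}^m w_j\,(P_j-P_{j-1}),\qquad
w_j=\chi_{j-1}\,\sigma^{(k)}(t_j).
$$
It is bounded independently of $m$. Indeed, fix $x$ and let $l$ be the first
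index with $\zeta(t_l)=0$, or $l=m+1$ if there is none. For $j>l$ we have
$w_j=0$. The term with $j=l$ has modulus at most one. For $j<l$ we have
$w_j=\chi_{j-1}$, and these numbers lie in $[0,1]$ and are nonincreasing in $j$.
Summation by parts bounds their contribution by $\max_j|P_j|$. Hence
\begin{equation}
|\Gamma|\le k+3. \label{gamma}
\end{equation}

We measure averages with probability densities $p_j$. The density
$p_0\in C_c^\infty(\R^n)$ is arbitrary, and $p_j$ is proportional to
$p_{j-1}\eta(t_j)$. We write
$$
\langle F\rangle_j=\int p_jF\,dx,\qquad
[F]_j=\langle F\rangle_j-\langle F\rangle_{j-1}.
$$
Let $0<\tau\le1$. We choose $\lambda_1,\dots,\lambda_m$ in this order, each one
sufficiently large in terms of the previous ones, so that
\begin{equation}
\|g\|_{k-1}\le1,\qquad \|D^kg-\Gamma\|_0\le\tau, \label{one}
\end{equation}
\begin{equation}
|\langle\Gamma\rangle_j-P_j|\le\tau\qquad(0\le j\le m), \label{two}
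\end{equation}
\begin{equation}
\big|[\partial_zF]_j\big|\le\tau|z|\,\|DF\|_{L^\infty}
\qquad(1\le j\le m,\ z\perp\xi_j,\ F\mbox{ Lipschitz}). \label{three}
\end{equation}
Property (\ref{one}) can be achieved because $\chi_{j-1}$ has bounded
derivatives and does not depend on $\lambda_j$. For (\ref{two}), note that
$w_i=1$ on the support of $p_j$ when $i\le j$. When $i>j$, the average
$\langle w_i\rangle_j$ tends to zero as $\lambda_i\to\infty$, because
$\sigma^{(k)}$ has mean zero. Property (\ref{three}) is Proposition 3. By
(\ref{gamma}) and (\ref{one}), $\|g\|_k\le k+4$.

Suppose now that a field $V$ as in the statement exists, and let
$$
T=\partial_1^{k+1}V^1 .
$$
Below, the constants in $O(\tau)$ depend only on $n$, $k$ and $K$.

Consider first a step with $\xi_j=e_1$. Applying $\partial_1^k$ to the equation
for $V$ we find
$$
T=\partial_1^kg+{\rm const}-\sum_{i=2}^n\partial_i\big(\partial_1^kV^i\big).
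$$
The constant does not contribute to $[T]_j$. The sum contributes $O(\tau)$, by
(\ref{three}) with $z=e_i$. By (\ref{one}) and (\ref{two}) we obtain
\begin{equation}
[T]_j=\epsilon^k+O(\tau). \label{gain}
\end{equation}
Consider next a step with $\xi_j=\theta e_1+e_2$, where
$0\le\theta\le k\epsilon$. We use (\ref{three}) with $z=e_1-\theta e_2$. For
every derivative $F$ of $V^1$ of order $k$ it gives
$[\partial_1F]_j=\theta[\partial_2F]_j+O(\tau)$. After $k+1$ applications we
have $[T]_j=\theta^{k+1}[\partial_2^{k+1}V^1]_j+O(\tau)$, so
\begin{equation}
\big|[T]_j\big|\le2K(k\epsilon)^{k+1}+O(\tau). \label{loss}
\end{equation}
A cycle has one step of the first kind and $k+1$ steps of the second kind. By
(\ref{eps}), (\ref{gain}) and (\ref{loss}), it increases the average of $T$ by
at least $3\epsilon^k/4-O(\tau)$. We fix $\tau$, depending only on $n,k,K$ and
$\epsilon$, so that this is at least $\epsilon^k/2$. Then
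$$
\langle T\rangle_m-\langle T\rangle_0\ge L\epsilon^k/2>2K,
$$
which contradicts $|T|\le K$. Proposition 2 is proved.

\medskip
We can now give the {\bf proof of Theorem 2}. (For other uses of Baire's theorem
for the Jacobian equation, see \cite{gkl}.) For a closed ball $B\subset Q$ with
rational center and radius, and an integer $R\ge1$, let $E(B,R)$ be the set of
$\rho\in C^k(Q)$ for which (\ref{jac}) has a solution in $C^{k,1}(B)$ whose
derivatives of orders $0,\dots,k+1$ are bounded by $R$. This set is closed, by
the Arzel\`a--Ascoli theorem. It suffices to show that it has empty interior.

If it does not, there are a smooth function $\rho_0$ and a number $\delta>0$
such that $E(B,R)$ contains every $\rho$ with
$\|\rho-\rho_0\|_k\le(k+4)\delta$. We move the origin to the center of $B$, and
take $g$ from Proposition 2 with
$$
K=n!\,R^n/\delta .
$$
For $0<h\le1$ the function
$$
\rho_h(x)=\rho_0(x)+\delta h^kg(x/h)
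$$
belongs to $E(B,R)$. Let $A_h$ be a corresponding solution, let $\Pi_h$ be its
Taylor polynomial of degree $k$ at the origin, and write
$$
A_h(x)=\Pi_h(x)+h^{k+1}v_h(x/h).
$$
The coefficients of $\Pi_h$ are bounded. The map $v_h$ vanishes at the origin
together with its derivatives of order at most $k$, and $|D^{k+1}v_h|\le R$ on
$h^{-1}B$. Let $\Lambda_h$ be the adjugate of the matrix $DA_h(0)$. Along a
sequence $h\to0$ we have $\Lambda_h\to\Lambda$, and $v_h\to v$ in
$C^k_{loc}(\R^n)$, with $|D^{k+1}v|\le R$.

Now $DA_h(hy)=D\Pi_h(hy)+h^kDv_h(y)$. Because $k\ge1$, the terms of the
determinant that are nonlinear in $Dv_h$ are $O(h^{2k})=O(h^{k+1})$ for bounded
$y$. The adjugate of $D\Pi_h(hy)$ is $\Lambda_h+O(h)$. Dividing the equation by
$h^k$ we get, locally uniformly in $y$,
$$
\dv(\Lambda_hv_h)=\delta g+q_h+O(h),\qquad
q_h(y)=h^{-k}\big(\rho_0-\det D\Pi_h\big)(hy).
$$
This identity shows that $q_h$ converges locally uniformly along the sequence.
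Since $\rho_0$ is smooth, $D^{k+1}q_h=O(h)$, so the limit is a polynomial of
degree at most $k$. The field $V=\Lambda v/\delta$ satisfies $|D^{k+1}V|\le K$,
and $\dv V-g$ is such a polynomial. This contradicts the choice of $g$.

The perturbation $\rho_h-\rho_0$ depends only on $x_1,x_2$, so the same argument
applies in the subspace of functions of these two variables. The proof of
Theorem 2 is complete.

\section{The regularization issue}
When a volume preserving $C^r$ map is smoothed, its Jacobian acquires an error
that is small in $C^{r-1}$. By Theorem 2, this information alone does not allow
us to remove the error with a map that is $C^r$ close to the identity.
Proposition 1 supplies more: the error is the divergence of a field that is as
small as the displacement caused by the smoothing. The correction can then be
made at the scale of the smoothing. The principle that the correction should be
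local, and guided by the original map, is due to Avila (\cite{av}), who
implemented it by induction over the skeleta of a cubical decomposition.

\begin{thm}
Let $M$ and $N$ be closed $n$-dimensional manifolds with smooth volume forms
$\mu$ and $\nu$. Let $r\ge1$ be an integer, and let $f:M\to N$ be a $C^r$ map
with $f^*\nu=\mu$. Then $f$ is the $C^r$ limit of smooth maps $f_h$ with
$f_h^*\nu=\mu$. In particular, the smooth volume preserving diffeomorphisms of
$M$ are dense in the group of $C^r$ volume preserving diffeomorphisms.
\end{thm}
For the {\bf proof} we may assume that $M$ is connected. We regard $f$ as a map
into $\R^d$ and smooth it at scale $h$ with the operator
$$
S_h=I-\big(I-e^{h^2\Delta}\big)^{r+1}.
$$
By (\ref{heat}), the operator
$I-e^{h^2\Delta}=-\int_0^{h^2}\Delta e^{s\Delta}ds$ is uniformly bounded on each
$C^j$, and it maps $C^{j+1}$ to $C^j$ with norm at most $Ch$. Also, $S_h$ is a
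linear combination of the operators $e^{lh^2\Delta}$ with $1\le l\le r+1$. It
follows that
$$
\sum_{j=0}^r h^{j-r}\|S_hw-w\|_j+h\|S_hw\|_{r+1}
$$
is bounded both by $C\|w\|_r$ and by $Ch\|w\|_{r+1}$. Since $C^{r+1}$ is dense
in $C^r$, this expression tends to zero for $w=f$. So the smooth map $F_h=S_hf$
satisfies
\begin{equation}
\|F_h-f\|_j\le\epsilon_hh^{r-j}\quad(0\le j\le r),\qquad
1+\|F_h\|_{r+1}\le\epsilon_hh^{-1}, \label{F}
\end{equation}
with $\epsilon_h\to0$ as $h\to0$.

For small $h$, the segment from $f$ to $F_h$ lies in ${\cal U}$. The error in
the Jacobian,
$$
a=J[F_h]-1=J[F_h]-J[f],
$$
is a smooth function. By (\ref{F}), the chain rule and Proposition 1,
\begin{equation}
\|a\|_0\le C\epsilon_hh^{r-1},\quad \|a\|_r\le C\epsilon_hh^{-1},\quad
a=\dv W,\quad \|W\|_0\le C\epsilon_hh^r. \label{a}
\end{equation}
The field $W$ is small but not smooth. We replace it by the smooth field
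$$
V=e^{h^2\Delta}W-\nabla\int_0^{h^2}e^{s\Delta}a\,ds,
$$
which has the same divergence:
$$
\dv V=e^{h^2\Delta}a-\big(e^{h^2\Delta}a-a\big)=a .
$$
By (\ref{heat}), $\|V\|_j\le C\big(h^{-j}\|W\|_0+h\|a\|_j\big)$. Together with
(\ref{a}) this gives
$$
\|V\|_0\le C\epsilon_hh^r,\qquad \|V\|_r\le C\epsilon_h .
$$
For small $h$ we have $\|a\|_0\le1/2$, and we use this $V$ in (\ref{moser}). The
usual interpolation inequalities for products and quotients yield
$$
\|u_t\|_r\le C\big(\|V\|_r+\|V\|_0\|a\|_r\big)
\le C\big(\epsilon_h+\epsilon_h^2h^{r-1}\big),\qquad 0\le t\le1 .
$$
Hence the time one map $X_1$ tends to the identity in $C^r$. The map
$$
f_h=\pi\circ F_h\circ X_1
$$
is smooth, and $f_h^*\nu=X_1^*((1+a)\mu)=\mu$. Composition is continuous in the
$C^r$ topology on compact manifolds, so $f_h\to f$ in $C^r$.

If $f$ is a diffeomorphism then so is $f_h$ for small $h$, because
diffeomorphisms form a $C^1$ open set. Taking $(N,\nu)=(M,\mu)$, or $(M,-\mu)$
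for maps that reverse orientation, we obtain the last assertion of Theorem 3.

\end{document}
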